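\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cp}{\C_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\p}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}

\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\swapnumbers
\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\numberwithin{equation}{section}

\title[Hecke $L$-values in non-ordinary towers]{Central Hecke $L$-values in non-ordinary anticyclotomic towers}
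\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove generic non-vanishing for the central values of a self-dual Hecke character of weight one over a CM field, twisted by anticyclotomic characters of $\p$-power conductor. The prime $\p$ may have any degree, and is assumed to be odd and non-ordinary; every odd inert or ramified prime is allowed. More precisely, we show that among the twists with root number $+1$, those whose central value vanishes have density zero, with a power saving. Our main tool is a freeness theorem for the action of a local unitary group on theta functions near a torsion point of a formal group. It yields $p$-adic $L$-functions on polydiscs close to the boundary of the space of characters, which take the place of Katz's measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

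\subsection{Non-vanishing in anticyclotomic towers}
The central values in a family of self-dual $L$-functions are expected to vanish only rarely, unless the root number forces them to. Greenberg \cite{Gre} and Rohrlich \cite{Roh} established this for anticyclotomic twists of the Hecke characters of CM elliptic curves. We consider the same question over an arbitrary CM field.

Let $K$ be a CM field with maximal totally real subfield $F$, and let $\eta$ be the quadratic character of $K/F$. Let $\lambda$ be a unitary Hecke character of $K$ which is \emph{self-dual}, meaning that $\lambda|_{\A_F^\times}=\eta$. We assume that $\lambda$ has \emph{weight one}, meaning that $\lambda_\infty(z)=\prod_{\sigma\in\Phi}z_\sigma/|z_\sigma|$ for a CM type $\Phi$. Fix a prime $\p$ of $F$ above an odd prime $p$, and put
\[d=[F_\p:\Q_p].\]
Fix also a non-zero ideal $\mathfrak n$ of $\cO_K$, and let $\Xi$ be the group of finite order characters of $K^\times\A_F^\times\backslash\A_K^\times$ of conductor dividing $\mathfrak n\p^\infty$. Write $\Xi_n^+$ for the set of $\chi\in\Xi$ whose order has $p$-part $p^n$, and for which the root number $\varepsilon(\lambda\chi)$ is $+1$. This set has $O(p^{dn})$ elements, and the problem is to decide how many of them satisfy $L(\frac12,\lambda\chi)\ne0$.

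When $d=1$, Burungale--He--Tian--Ye \cite{BHTY} prove non-vanishing with finitely many exceptions in the anticyclotomic $\Z_p$-extension. When $d>1$ a Galois orbit of characters, which has $O(p^n)$ elements, is a negligible part of the family, and much less is known. The method of Hida \cite{Hid}, developed further by Hsieh \cite{Hs1}, produces infinitely many non-zero values under various hypotheses; see \cite[\S1.1]{BHKO} for its present status. The results of Cornut--Vatsal \cite{CV} on Rankin--Selberg $L$-functions are likewise existence statements.

The situation is better when $\Phi$ is $p$-ordinary. The central values are then interpolated by Katz's bounded measure \cite{Kat}, whose non-triviality is studied in \cite{Hs2,BH}, and by a theorem of Monsky \cite{Mon} a non-zero measure on $\Z_p^d$ kills only $O(p^{(d-1)n})$ characters of order $p^n$. This measure is not available at other primes. Substitutes have been constructed over imaginary quadratic fields \cite{Rub,BKO,BKNO,AI}, but for non-split primes with $d>1$ we know of no published result which gives even a positive proportion of non-zero values in general.

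We say that $\p$ is \emph{non-ordinary} for $\lambda$ if there is an isomorphism $\iota:\C\to\Qpbar$ such that every place of $K$ above $\p$ is induced by $\iota\circ\sigma$ for some $\sigma\in\Phi$. This is automatic if $\p$ is inert or ramified in $K$. It also holds for every split $\p$ with $d>1$ if $\operatorname{Aut}(\C)$ permutes the CM types of $K$ transitively. Our main result recovers Monsky's bound at these primes, up to a power of $n$.

\begin{ithm}\label{thm:A}
Suppose that $\p$ is odd and non-ordinary for $\lambda$. Then for $n\ge1$,
\[\#\{\chi\in\Xi_n^+ : L(\tfrac12,\lambda\chi)=0\}=O\bigl(n^{d-1}p^{(d-1)n}\bigr).\]
\end{ithm}

There is no condition on the conductor of $\lambda$, on the class number of $K$, or on the ramification of $p$ in $K$. The proof also gives the size of the family, and hence the following statement.

\begin{ithm}\label{thm:B}
Suppose in addition that $\varepsilon(\lambda\chi)=+1$ for some $\chi\in\Xi$. Then $\bigcup_{i\le n}\Xi_i^+$ has $\asymp p^{dn}$ elements for large $n$, and the proportion of them for which $L(\frac12,\lambda\chi)\neq0$ tends to $1$.
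\end{ithm}

We do not prove that the set of exceptions is finite, and we do not treat central derivatives.

\subsection{Resolvents on formal groups}
By work of Rogawski \cite{Rog} and Yang \cite{Yan}, the value $L(\frac12,\lambda\chi)$ is non-zero as soon as a certain period of a theta function on $U(1)$ is non-zero. Finis \cite{Fin} used these periods to study split primes of imaginary quadratic fields. Concretely, the period is a resolvent
\[\sum_{\gamma}\chi(\gamma)\Theta(\gamma x),\]
where $\Theta$ is a theta function on a CM abelian variety, $x$ is a $\p$-power torsion point, and $\gamma$ runs over a finite quotient of a group $\Gamma\cong\Z_p^d$ of norm one units of $K_\p$.

At a non-ordinary prime $x$ lies on a formal group $\cG$ of dimension $d$. We expand $\Theta$ on $\cG$, in the spirit of \cite{BK}. The group $\Gamma$ then acts on power series by the rule $(\gamma f)(y)=c_\gamma(y)f(\gamma y)$, for a cocycle $c$. We prove that almost all of the resolvents of \emph{any} non-zero integral power series over a $p$-adic field are non-zero (Theorem~\ref{thm:local}).

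\subsection{Freeness near the boundary}
Suppose that $\chi$ has order $p^n$, so that the coordinates of $x$ have valuation about $p^{-n}$. If $\gamma\in\Gamma^{p^m}$, then $c_\gamma$ varies near $x$ by amounts of valuation about $p^{m-n}$. On the other hand, $\gamma$ moves points by amounts of valuation at least about $p^{m/s-n}$, where $s$ is the largest slope of $\cG$. Non-ordinarity says that $s<1$. Thus for large $m$ the operator $\gamma$ is a small perturbation of multiplication by $c_\gamma$.

The functions $c_\gamma$ define a finite flat map from a neighbourhood $Y$ of $x$ to a polydisc, and we compute its degree using the Hodge--Tate decomposition. Finiteness, rank and reflexivity all survive the perturbation. It follows that $\cO(Y)$ is free of rank one over the ring of functions on a polydisc of characters. The coordinate of $\Theta$ with respect to a generator is an analytic function whose zeros detect the vanishing of the resolvents. Its growth can be bounded uniformly in $n$, which allows us to count those of its zeros that have finite order.

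\subsection{Organisation of the paper}
Sections~\ref{sec:formal}--\ref{sec:resolvents} are purely local. Section~\ref{sec:formal} collects estimates on formal groups with complex multiplication. The degree computation occupies Section~\ref{sec:degree}, and the freeness theorem is proved in Section~\ref{sec:free}. We deduce the non-vanishing of resolvents in Section~\ref{sec:resolvents}. In Section~\ref{sec:global} we introduce theta functions and prove Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection{Notation and Conventions}
We fix $\iota$ as in the definition of a non-ordinary prime, and use it to identify $\C$ with $\Qpbar\subset\Cp$. The valuation $v$ on $\Cp$ satisfies $v(p)=1$, and $|a|=p^{-v(a)}$. The valuation of a tuple is the minimum of the valuations of its entries. We choose a homomorphism $t\mapsto\varpi_t$ from $\Q$ to $\Cp^\times$ with $v(\varpi_t)=t$.

Affinoids are taken over $\Cp$. If $Y$ is a reduced affinoid, then $\|\cdot\|_Y$ is the supremum norm on $\cO(Y)$, and $\cO(Y)^\circ$ is its unit ball. Haar measures on compact groups have mass one. The constants implied by $O$, $\ll$ and $\asymp$ may depend on the data that have been fixed, but never on $n$ or on the points and characters under consideration.

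\section{Formal groups with complex multiplication}\label{sec:formal}

In this section we describe the local objects that we will work with, and prove some basic estimates for them. The objects themselves will be constructed in Subsection~\ref{subsec:integrality}.

\subsection{The local setting}\label{subsec:setting}
Write $V=K_\p=\prod_{w|\p}K_w$, and let $V^-$ be the space of elements of trace zero to $F_\p$. Fix a non-zero $\delta\in V^-$ and a non-trivial character $\psi_\p$ of $F_\p$, and put
\[e(y,y')=\psi_\p\bigl(\tfrac12\Tr_{K_\p/F_\p}(\delta y\bar y')\bigr).\]
This is a perfect alternating pairing $V\times V\to\mu_{p^\infty}$, and $e(ay,y')=e(y,\bar ay')$. For $x\in K_\p^\times$ the subspace $V^-x$ is its own annihilator. Fix a self-dual $\Z_p$-lattice $T=\bigoplus_wT_w$ in $V$. The order $\fo=\{a\in K_\p: aT\subseteq T\}$ is stable under conjugation.

Let $\cG=\prod_w\cG_w$ be a $p$-divisible group with an action of $\fo$, defined over the integers of a finite extension of $\Q_p$, whose group of torsion points is identified with $V/T$ as an $\fo$-module. We make two assumptions.
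\begin{itemize}
\item The algebra $K_\p$ acts on $\Lie\cG\otimes\Cp$ through $d$ homomorphisms $\sigma:K_\p\to\Cp$, whose restrictions to $F_\p$ are distinct.
\item Each $\cG_w$ has positive dimension.
\end{itemize}
Put $s_w=\dim\cG_w/[K_w:\Q_p]$. Then $s_w+s_{\bar w}=1$, so that
\[s:=\max_ws_w<1.\]
The special fibre of $\cG_w$ is isoclinic of slope $s_w>0$, because a field whose degree is its height acts on it up to isogeny. In particular $\cG$ is connected.

Choose coordinates on each $\cG_w$. These identify $\cG(\cO_{\Cp})$ with the open unit polydisc of dimension $d$, and we refer to its elements simply as \emph{points}. We write the group law additively, and put $R=\cO_{\Cp}[[X_1,\dots,X_d]]$. For $t>0$ the ball $B(t)=\{y:v(y)\ge t\}$ is an $\fo$-submodule, and its cosets are polydiscs.

Fix a $\Z_p$-lattice $\ft$ in $V^-$ contained in $p\fo$, and set $\Gamma=\exp(\ft)$ and $\Gamma_a=\exp(p^a\ft)$. Note that $\exp(\xi)-1\in\xi\fo^\times$ for $\xi\in\ft$. Let $\gamma_1,\dots,\gamma_d$ be a $\Z_p$-basis of $\Gamma$.

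\begin{defn}\label{defn:cocycle}
A \emph{theta cocycle} is a family $(c_\gamma)_{\gamma\in\Gamma}$ of units of $R$ such that
\begin{enumerate}
\item $c_{\gamma\gamma'}(y)=c_\gamma(\gamma'y)c_{\gamma'}(y)$ for all points $y$, and
\item $c_\gamma(y)=e(\gamma y,y)$ whenever $y\in V$ and $\gamma y-y\in T$.
\end{enumerate}
\end{defn}

We fix a theta cocycle, and let $\Gamma$ act on functions by
\begin{equation}\label{eq:action}
(\gamma f)(y)=c_\gamma(y)f(\gamma y).
\end{equation}

\subsection{Estimates}
For an integer $a\ge0$, let $P_a\in\fo$ be the element with components $p^{\lfloor s_wa\rfloor}$.

\begin{lem}\label{lem:growth}
\begin{enumerate}
\item If $f\in R$, then $v(f(y+y')-f(y))\ge v(y')$. If $f$ vanishes on the kernel of an isogeny $P\in\fo$, then $v(f(y))\ge v(Py)$.
\item For points $y$ of $\cG_w$, and uniformly in $a\ge 0$,
\[\min(v(p^ay),1)\asymp\min(p^{a/s_w}v(y),1).\]
\item There is a constant $C$ such that $\ker P_{a-C}\subseteq B(p^{-a})$ for $a\geq C$, and such that every torsion point of $B(p^{-a})$ lies in $\ker P_{a+C}$.
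\end{enumerate}
\end{lem}

\begin{proof}
The first assertion of (1) is clear. For the second, $\ker P$ is finite flat with reduced generic fibre, so $f$ lies in the ideal generated by the $P^*X_i$.

Over $\overline{\mathbb F}_p$, the group $\cG_w$ is isogenous to one on which a power of Frobenius is equal to a power of $p$. Hence in the special fibre the kernel of $p^a$ lies between two Frobenius kernels of heights $a/s_w+O(1)$. Equivalently, modulo a uniformiser of the base, the ideal generated by the $[p^a]^*X_i$ lies between two powers of the augmentation ideal whose exponents are $\asymp p^{a/s_w}$. This gives (2). Part (3) follows from (2), since each $B(t)$ contains only finitely many torsion points.
\end{proof}

By Cartier duality, each $\tau\in T$ determines a homomorphism $h_\tau:\cG\to\widehat{\mathbb G}_m$ over $\cO_{\Cp}$, with $h_\tau(y)=e(\tau,y)$ for $y\in V$. We regard $h_\tau$ as a unit of $R$.

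\begin{lem}\label{lem:cocycle}
Let $\gamma\in\Gamma_a$, and let $y$ be a point. The following hold uniformly in $a,b\ge0$.
\begin{enumerate}
\item $v(c_\gamma(y)-1)\gg\min(p^av(y),1)$.
\item $v\bigl(c_{\gamma^{p^b}}(y)-c_\gamma(y)^{p^b}\bigr)\gg\min(p^{b+a/s}v(y),1)$.
\item If $x\in p^{-a}T$ and $\tau=(\gamma-\gamma^{-1})x$, then
\[v\bigl(c_\gamma(x+y)-c_\gamma(x)c_\gamma(y)h_\tau(y)\bigr)\ge v(p^ay).\]
\end{enumerate}
\end{lem}

\begin{proof}
If $y\in V$ and $P_ay\in T$, then $c_\gamma(y)=e((\gamma-1)y,y)=1$, because $\lfloor s_wa\rfloor+\lfloor s_{\bar w}a\rfloor\le a$. So (1) follows from Lemma~\ref{lem:growth}. Similarly, Definition~\ref{defn:cocycle}(2) shows that the function of $y$ in (3) vanishes on $p^{-a}T$, and (3) follows.

For (2), let $0\le i<b$ and $\gamma'=\gamma^{p^i}$. The cocycle relation gives $c_{\gamma'^p}(y)=\prod_{j=0}^{p-1}c_{\gamma'}(\gamma'^jy)$, so that
\[v\bigl(c_{\gamma'^p}(y)-c_{\gamma'}(y)^p\bigr)\ge v(p^{a+i}y)\gg\min(p^{(a+i)/s}v(y),1).\]
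We have $v(u^q-u'^q)\ge\min(q\,v(u-u'),1)$ for $u,u'\in\cO_{\Cp}$ and any power $q$ of $p$. Apply this with $q=p^{b-i-1}$, and combine the resulting congruences for all $i$.
\end{proof}

\subsection{Lagrangian homomorphisms}
Lemma~\ref{lem:cocycle}(3) will let us approximate the cocycle by homomorphisms of the following kind.

\begin{lem}\label{lem:etale}
Let $x\in K_\p^\times$, and let $\tau_1,\dots,\tau_d\in T$ be a $\Q_p$-basis of $V^-x$. Then $h=(h_{\tau_j})_j:\cG\to\widehat{\mathbb G}_m^d$ induces an isomorphism of Lie algebras over $\Cp$. In particular, the solutions of $h(y)=1$ are torsion points, and have multiplicity one.
\end{lem}

\begin{proof}
Extend $\tau\mapsto dh_\tau$ to a $\Q_p$-linear map from $V$ to the dual of $\Lie\cG\otimes\Cp$. Its image spans the target over $\Cp$, by \cite[\S4]{Tat}. Let $(l_\sigma)$ be a basis of eigenvectors for $K_\p$ in $\Lie\cG\otimes\Cp$. Then $dh_{ax}(l_\sigma)=\sigma(\bar a)\,dh_x(l_\sigma)$ for $a\in K_\p$. As $V=K_\p x$, each $dh_x(l_\sigma)$ is non-zero. The restrictions of the $\sigma$ to $V^-=\delta F_\p$ are linearly independent, so the matrix $(dh_{\tau_j}(l_\sigma))$ is invertible. Finally, if $h(y)=1$, then $dh(\log y)=0$, so $\log y=0$ and $y$ is torsion.
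\end{proof}

Let $h^0$ be the homomorphism attached to $x=1$ and to a fixed basis of $\ft\cap T$.

\begin{lem}\label{lem:near torsion}
There is a constant $C_1$ with the following property. If $a\ge0$ and $v(h^0(y)-1)\ge C_1p^{-a}$, then $v(p^a(y-z))\ge1$ for some torsion point $z$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:etale} and the inverse function theorem, there is an integer $b\ge0$ such that $h^0(B(1))$ contains every $u$ with $v(u-1)\ge b$. Take $C_1=p^b$. Repeated use of the inequality $v(u^p-1)\ge\min(p\,v(u-1),v(u-1)+1)$ shows that $v(h^0(p^ay)-1)\ge b$. So $h^0(p^ay)=h^0(y_1)$ for some $y_1\in B(1)$. Then $p^ay-y_1$ is torsion, and we write it as $p^az$.
\end{proof}

\section{The cocycle near a torsion point}\label{sec:degree}

The aim of this section is to show that, close to a torsion point of large order, the cocycle defines a finite map whose degree is an index of subgroups of $\Gamma$.

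\subsection{Rouch\'e's theorem}
For rational $t>0$, write $\partial B(t)=\{y:v(y)=t\}$. We will use the following standard fact.

\begin{lem}\label{lem:rouche}
Let $B=B(t)$, let $S$ be a closed unit polydisc, and let $f$ be a $d$-tuple of analytic functions on $B\times S$ with no zero on $\partial B\times S$. Then the zero scheme of $f$ is finite and flat over $S$.

Consequently, if $f$ and $g$ are $d$-tuples of analytic functions on $B$ such that $v(f(y)-g(y))>v(f(y))$ for all $y\in\partial B$, then they have the same number of zeros, counted with multiplicity.
\end{lem}

\begin{proof}
Let $Z$ be the zero scheme. By the maximum principle, the functions $X_i/\varpi_t$ have supremum less than one on $Z$. The canonical reduction of $Z$ is finite over that of $B\times S$, and hence over that of $S$. So $Z\to S$ is finite, by \cite[\S6.3.5]{BGR}. Thus $Z$ is a complete intersection, finite over a regular space of the same dimension, and it is therefore flat. For the last assertion, apply this to $f+u(g-f)$, with $u$ in the closed unit disc.
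\end{proof}

\subsection{The degree}
Fix a constant $C_0$. Let $V_n$ be the set of $x\in V$ such that, for each $w$, the component $x_w$ has order $p^{N_w}$ modulo $T_w$ with $|N_w-s_wn|\le C_0$. By Lemma~\ref{lem:growth}(3) we have $v(x)\gg p^{-n}$ for $x\in V_n$.

\begin{prop}\label{prop:degree}
There are positive integers $k$ and $m$ such that the following holds for all large $n$ and all $x\in V_n$. Choose a rational number $r_0\in[p^{k-n},2p^{k-n}]$ which is not the valuation of a torsion point, and put
\[B=B(r_0),\quad r=p^{k+m-n},\quad c_j=c_{\gamma_j^{p^m}},\quad \Gamma_x=\{\gamma\in\Gamma:\gamma x-x\in B\}.\]
\begin{enumerate}
\item We have $v(\gamma y-y)\ge5r$ for $\gamma\in\Gamma_m$ and $y\in x+B$. In particular $\Gamma_m\subseteq\Gamma_x$.
\item We have $\min_jv(c_j(x+y)-c_j(x))<r$ for $y\in\partial B$.
\item The equations $c_j(x+y)=c_j(x)$, for $1\le j\le d$, have exactly $[\Gamma_x:\Gamma_m]$ solutions $y\in B$, counted with multiplicity.
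\end{enumerate}
\end{prop}

\begin{proof}
We take $k$ large, then $m$ large in terms of $k$, and then $n$ large in terms of both. In this proof the implied constants are independent of $k$ and $m$.

For $\gamma$ and $y$ as in (1), we have $v(\gamma y-y)\ge v(p^my)\gg p^{m/s-n}$. Since $s<1$, this proves (1).

Let $N=\max_wN_w=sn+O(1)$, and put $\epsilon=p^{N-n}$, which tends to zero as $n$ grows. Put $\Lambda=p^N\ft x\subseteq T$. For large $n$, the elements
\[\tau_j=\bigl(\gamma_j^{p^N}-\gamma_j^{-p^N}\bigr)x\]
form a basis of $\Lambda$. Let $h=(h_{\tau_j})_j$. We begin by showing that
\begin{equation}\label{eq:lower}
v(h(y)-1)\ll\epsilon p^{sk}\qquad\text{for }y\in\partial B.
\end{equation}
Choose a constant $C$ such that $\beta=p^{N+C}x$ always lies in $\fo$. Each component of $h^0\circ\bar\beta$ has the form $h_\tau$ with $\tau\in\Lambda$, so $v(h^0(\bar\beta y)-1)\ge v(h(y)-1)$. Suppose that $v(h(y)-1)\ge C_1\epsilon p^i$ for an integer $0\le i\le k$. As $\bar\beta$ is surjective on torsion points, Lemma~\ref{lem:near torsion} provides a torsion point $z$ with
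\[v\bigl(p^{n-N-i}\bar\beta(y-z)\bigr)\ge1.\]
The $w$-component of $p^{n-N-i}\bar\beta$ has valuation $n-i-s_{\bar w}n+O(1)=s_wn-i+O(1)$. So Lemma~\ref{lem:growth}(2) gives $v(y-z)\gg p^{i/s-n}$. But $v(z)\ne r_0=v(y)$, and hence $v(y-z)\le r_0$. It follows that $i\le sk+O(1)$, which proves \eqref{eq:lower}.

Next we compare $h$ with the cocycle. Put $b_j(y)=c_j(x+y)/c_j(x)$ and $q=p^{N-m}$, and let $y\in B$. Write $\gamma=\gamma_j^{p^N}$. The three parts of Lemma~\ref{lem:cocycle} give
\begin{align*}
v(c_\gamma(y)-1)&\gg\epsilon p^k,\\
v\bigl(b_j(y)^q-c_\gamma(x+y)/c_\gamma(x)\bigr)&\gg\epsilon p^{(1/s-1)m},\\
v\bigl(c_\gamma(x+y)/c_\gamma(x)-c_\gamma(y)h_{\tau_j}(y)\bigr)&\ge v(p^Ny)\gg1.
\end{align*}
Also $(b_j-1)^q\equiv b_j^q-1$ modulo $p$. By \eqref{eq:lower} and our choice of $k$, $m$ and $n$, we obtain
\begin{equation}\label{eq:compare}
v\bigl((b_j(y)-1)^q-(h_{\tau_j}(y)-1)\bigr)>v(h(y)-1)\qquad\text{for }y\in\partial B\text{ and all }j.
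\end{equation}
In particular $\min_jv(b_j(y)-1)=q^{-1}v(h(y)-1)\ll p^{sk+m-n}$ on $\partial B$, and (2) follows.

It remains to count solutions. By Lemma~\ref{lem:etale}, the number of zeros of $h-1$ in $B$ is $[\Lambda^\perp\cap\widetilde B:T]$, where $\widetilde B$ is the preimage of $B$ in $V$. Put $W=V^-x$. The lattice $\Lambda$ has bounded index in $T\cap W$, and $(T\cap W)^\perp=T+W$. Thus $\Lambda^\perp\subseteq p^{-O(1)}T+W\subseteq\widetilde B+W$ for large $n$, and so $\Lambda^\perp\cap\widetilde B$ surjects onto $\Lambda^\perp/(T+W)$. Therefore
\[[\Lambda^\perp\cap\widetilde B:T]=[T\cap W:\Lambda]\,[\widetilde B\cap W:T\cap W]=[\ft_x:p^N\ft],\]
where $\ft_x=\{\xi\in V^-:\xi x\in\widetilde B\}$. Lemma~\ref{lem:growth}(3) shows that $\ft_x\subseteq\ft$ for large $k$, so that $\Gamma_x=\exp(\ft_x)$.

By \eqref{eq:compare} and Lemma~\ref{lem:rouche}, the tuple $((b_j-1)^q)_j$ has $[\Gamma_x:\Gamma_N]$ zeros in $B$. Raising each member of a regular sequence of length $d$ to the $q$th power multiplies the colength by $q^d=[\Gamma_m:\Gamma_N]$. This proves (3).
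\end{proof}

\section{A free module of rank one}\label{sec:free}

From now on $k$ and $m$ are fixed as in Proposition~\ref{prop:degree}, and implied constants may depend on them. In this section we fix a large $n$ and an element $x\in V_n$, and we keep the notation of that proposition. The letter $t$ denotes either $r$ or $2r$, and we assume that $n$ is large enough that $(d+1)t<1$.

\subsection{Polydiscs of characters}
Let $H\cong\Z_p^d$ be a group containing $\Gamma_m$ with finite index. Let $\cW_t(H)$ be the space of continuous characters $\chi:H\to\Cp^\times$ such that
\[v\bigl(\chi(\gamma_j^{p^m})-c_j(x)\bigr)\ge t\qquad(1\le j\le d).\]
Write $A_t(H)$ for its ring of analytic functions, and $[h]$ for the function $\chi\mapsto\chi(h)$. The ring $A_t:=A_t(\Gamma_m)$ is the Tate algebra in the variables
\[Z_j=\bigl([\gamma_j^{p^m}]-c_j(x)\bigr)/\varpi_t.\]

\begin{lem}\label{lem:discs}
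Choose a basis $(\eta_j)$ of $H$ and powers $q_j$ of $p$ such that $(\eta_j^{q_j})$ is a basis of $\Gamma_m$. Let $\chi_0$ be a character of $H$ with $\chi_0(\gamma_j^{p^m})=c_j(x)$ for all $j$.
\begin{enumerate}
\item $\cW_t(H)$ is the polydisc defined by $v(\chi(\eta_j)-\chi_0(\eta_j))\ge t/q_j$.
\item Each $E\in A_t(H)$ is uniquely of the form $\sum_hE_h[h]$, with $E_h\in A_t$ and $h$ running over representatives of $H/\Gamma_m$. We have $\|E\|\le\max_h\|E_h\|\le p^{dt}\|E\|$.
\item If $\|E\|\le1$ and $q=\max_jq_j$, then $\|E^q-E_0\|\le p^{t-1}$ for some $E_0\in A_t$.
\end{enumerate}
\end{lem}

\begin{proof}
The condition defining $\cW_t(H)$ says that $\chi\equiv\chi_0$ modulo $\varpi_t$ on $\Gamma_m$, and so it can be tested on any basis of $\Gamma_m$. Since $t<1$ and $(a-b)^{q_j}\equiv a^{q_j}-b^{q_j}$ modulo $p$, we obtain (1).

Put $Z_j'=([\eta_j]-\chi_0(\eta_j))/\varpi_{t/q_j}$. The same congruence shows that the $Z_j'^{\,q_j}$ are congruent modulo $\varpi_{1-t}$ to a system of coordinates for $A_t$. This gives (3). It also shows that the monomials $\prod_jZ_j'^{\,\nu_j}$ with $0\le\nu_j<q_j$ form a basis of $A_t(H)^\circ$ over $A_t^\circ$. After multiplication by $\varpi_{dt}$, each of them is an integral combination of the $[h]$, and (2) follows.
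\end{proof}

\subsection{Two module structures}
Consider the affinoid
\[Y_t=\{y\in x+B: v(c_j(y)-c_j(x))\ge t\text{ for all }j\},\]
and the functions $z_j=(c_j-c_j(x))/\varpi_t$ on it. By Proposition~\ref{prop:degree} and Lemma~\ref{lem:rouche}, the homomorphism $E\mapsto E(z)$ makes $\cO(Y_t)$ a finite flat $A_t$-algebra of rank $[\Gamma_x:\Gamma_m]$. In particular $\|E(z)f\|=\|E\|\,\|f\|$ for $f\in\cO(Y_t)$, by \cite[\S3.8.1]{BGR}.

The set $Y_t$ is stable under translation by $B(t)$. It is also stable under $\Gamma_x$. Indeed, $\Gamma_x$ preserves $x+B$, and the cocycle relation gives
\[c_j(\gamma y)/c_j(y)=c_\gamma(\gamma_j^{p^m}y)/c_\gamma(y),\]
which is congruent to $1$ modulo $\varpi_{5r}$ by Proposition~\ref{prop:degree}(1). So \eqref{eq:action} defines an isometric action of $\Gamma_x$ on $\cO(Y_t)$, which is continuous by Lemma~\ref{lem:cocycle}(1). We define commuting operators
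\[D_j=\bigl(\gamma_j^{p^m}-c_j(x)\bigr)/\varpi_t.\]

\begin{lem}\label{lem:perturb}
Let $Y$ be an affinoid subdomain of $Y_t$ which is stable under translation by the points of valuation greater than $t$. Then the $D_j$ act on $\cO(Y)$ with norm at most one, and for each $E\in A_t$ the operator $E(D)-E(z)$ has norm at most $p^{-r}\|E\|$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:degree}(1), the group $\Gamma_m$ preserves $Y$. Cauchy's estimate on the open polydisc $\{y+y':v(y')>t\}$ gives
\[|f(\gamma y)-f(y)|\le p^{t-5r}\|f\|_Y\qquad(f\in\cO(Y),\ y\in Y,\ \gamma\in\Gamma_m).\]
Since $(D_jf-z_jf)(y)=\varpi_t^{-1}c_j(y)\bigl(f(\gamma_j^{p^m}y)-f(y)\bigr)$, the operator $D_j-z_j$ has norm at most $p^{2t-5r}\le p^{-r}$. The lemma follows.
\end{proof}

Thus $E\mapsto E(D)$ is a second action of $A_t$ on $\cO(Y_t)$, and
\begin{equation}\label{eq:isometric}
\|E(D)f\|=\|E\|\,\|f\|.
\end{equation}
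In this action $[\gamma]$ acts as $\gamma$ for each $\gamma\in\Gamma_m$. By Lemma~\ref{lem:discs}(2), it extends uniquely to an action $(E,f)\mapsto E\cdot f$ of $A_t(\Gamma_x)$ in which $[\gamma]$ acts as $\gamma$ for each $\gamma\in\Gamma_x$. These actions are compatible with restriction from $t=r$ to $t=2r$.

\begin{lem}\label{lem:norms}
For $E\in A_t(\Gamma_x)$ and $f\in\cO(Y_t)$, we have
\[p^{-dt}\|E\|\,\|f\|\le\|E\cdot f\|\le p^{dt}\|E\|\,\|f\|.\]
\end{lem}

\begin{proof}
The upper bound follows from Lemma~\ref{lem:discs}(2). For the lower bound, assume that $\|E\|=\|f\|=1$, and take $q$ and $E_0$ as in Lemma~\ref{lem:discs}(3). Then $\|E_0\|=1$, so $\|E_0\cdot f\|=1$ by \eqref{eq:isometric}, while $\|(E^q-E_0)\cdot f\|\le p^{dt+t-1}<1$. Hence $1=\|E^{q-1}\cdot(E\cdot f)\|\le p^{dt}\|E\cdot f\|$.
\end{proof}

\subsection{Freeness}

\begin{thm}\label{thm:free}
The $A_t(\Gamma_x)$-module $M=\cO(Y_t)$ is free of rank one.
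\end{thm}

\begin{proof}
The unit ball $M^\circ$ is finite over $A_t^\circ$ for the action through $z$, by the Grauert--Remmert finiteness theorem \cite[\S6.4.1]{BGR}. The two actions of $A_t^\circ$ agree on $M^\circ/\varpi_rM^\circ$. As $M^\circ$ is complete, it is also finite for the action through $D$. It is torsion-free for both actions.

Let $\mathfrak q$ be the prime of $A_t^\circ$ consisting of the elements of norm less than one. The localisation of $A_t^\circ$ at $\mathfrak q$ is a valuation ring. So the rank of a finite torsion-free $A_t^\circ$-module is the dimension of its fibre at $\mathfrak q$, and the two actions give $M$ the same rank $[\Gamma_x:\Gamma_m]$. Together with Lemmas~\ref{lem:discs} and~\ref{lem:norms}, this shows that $M$ is a finite torsion-free module of rank one over $A_t(\Gamma_x)$. This ring is a Tate algebra, and so is factorial. It therefore suffices to prove that $M$ is reflexive.

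Let $f$ lie in the reflexive hull of $M$, and suppose that the ideal $I=\{E\in A_t:E\cdot f\in M\}$ is proper. Then $I$ has height at least two. After a change of coordinates, $I$ contains a Weierstrass polynomial $E_1$ in the last variable. So $A_t/I$ is finite over the Tate algebra in the other $d-1$ variables, and for dimension reasons $I$ contains an element $E_2$ of that algebra of norm one. The reductions of $E_1$ and $E_2$ are coprime. Hence $E_1,E_2$ is a regular sequence on $A_t^\circ/p^a$ for each $a$. Passing to the limit over $a$ gives an exact sequence
\[0\to A_t\to A_t\langle E_1^{-1}\rangle\oplus A_t\langle E_2^{-1}\rangle\to A_t\langle(E_1E_2)^{-1}\rangle.\]
We tensor this with $M$, using the flat action through $z$. Writing $Y^{(i)}$ for the locus in $Y_t$ where $|E_i(z)|=1$, we obtain an exact sequence
\begin{equation}\label{eq:hartogs}
0\to M\to\cO(Y^{(1)})\oplus\cO(Y^{(2)})\to\cO(Y^{(1)}\cap Y^{(2)}).
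\end{equation}
Flatness also shows that $M\to\cO(Y^{(1)})$ is injective.

Lemma~\ref{lem:perturb} applies to $Y^{(1)}$, to $Y^{(2)}$ and to their intersection. It shows that $E_i(D)$ is invertible on $\cO(Y^{(i)})$ and on $\cO(Y^{(1)}\cap Y^{(2)})$. Put $f_i=E_i\cdot f\in M$. Since $E_2(D)f_1=E_1(D)f_2$, the functions $E_i(D)^{-1}f_i\in\cO(Y^{(i)})$ agree on the intersection. By \eqref{eq:hartogs} they come from some $f'\in M$. Then $E_1\cdot f'=f_1=E_1\cdot f$, so $f=f'\in M$. This contradicts the assumption on $I$.
\end{proof}

\section{Non-vanishing of resolvents}\label{sec:resolvents}

We now combine Theorem~\ref{thm:free} with a bound for the number of torsion zeros of an analytic function.

\subsection{Zeros at roots of unity}

\begin{lem}\label{lem:count}
Let $n\ge1$, let $r_1,\dots,r_d\asymp p^{-n}$ be positive rational numbers, and let $a_1,\dots,a_d\in\cO_{\Cp}$. Let $E$ be an analytic function of norm at most one on the polydisc $\{u:v(u_j-a_j)\ge r_j\}$, whose norm on the smaller polydisc $\{u:v(u_j-a_j)\ge2r_j\}$ is $p^{-b}>0$. Then the number of zeros of $E$ in the smaller polydisc which lie in $\mu_{p^\infty}^d$ is
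\[O\bigl(bp^n(np^n)^{d-1}\bigr).\]
\end{lem}

\begin{proof}
Suppose first that $d=1$, and let $\alpha_1,\dots,\alpha_\nu$ be the zeros of $E$ in the smaller disc. The Newton polygon shows that $\nu r_1\le b$, which proves this case.

We need a little more for the induction. We may assume that the set $S$ of $p$-power roots of unity in the smaller disc is non-empty. It is then a coset of some $\mu_{p^l}$, with $p^l\ll p^n$. For each $i$ choose $\zeta_i\in S$ as close as possible to $\alpha_i$. Then $v(\zeta-\alpha_i)\le v(\zeta-\zeta_i)$ for $\zeta\in S$, and $\sum_{\zeta\ne\zeta_i}v(\zeta-\zeta_i)=l$. By Weierstrass preparation, $v(E(\zeta))=b+\sum_i(v(\zeta-\alpha_i)-2r_1)$. So if $S'=S\setminus\{\zeta_1,\dots,\zeta_\nu\}$, then
\begin{equation}\label{eq:jensen}
\#(S\setminus S')\ll bp^n,\qquad\sum_{\zeta\in S'}v(E(\zeta))\le bp^l+\nu l\ll bnp^n.
\end{equation}

Now let $d>1$, and expand $E$ as a power series in the $(u_j-a_j)/\varpi_{2r_j}$ with $j<d$. The coefficients are functions of $u_d$ of norm at most one on the larger disc. One of them, say $E'$, has norm $p^{-b}$ on the smaller disc. Define $S$ and $S'$ using $E'$. There are $O(bp^n\cdot p^{(d-1)n})$ tuples of roots of unity in the smaller polydisc whose last coordinate lies in $S\setminus S'$. For $\zeta\in S'$, the function $E(\,\cdot\,,\zeta)$ has norm at least $|E'(\zeta)|$ on the smaller polydisc of dimension $d-1$. By induction it contributes $O\bigl(v(E'(\zeta))\,p^n(np^n)^{d-2}\bigr)$ zeros. We conclude by summing over $\zeta$ and using \eqref{eq:jensen}.
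\end{proof}

\subsection{The local theorem}

\begin{defn}
Let $\chi$ be a character of a group containing $\Gamma$. We say that $x\in V$ \emph{supports} $\chi$ if $\chi(\gamma)=e(\gamma x,x)$ for all $\gamma\in\Gamma$ with $\gamma x-x\in T$.
\end{defn}

The integral in the next theorem vanishes for trivial reasons if $x$ does not support $\chi$. We allow a group slightly larger than $\Gamma$, in order to accommodate class groups in the global application.

\begin{thm}\label{thm:local}
Let $H\cong\Z_p^d$ contain $\Gamma$ with finite index. Let $(f_h)_{h\in H}$ be elements of $R$ satisfying $f_{h\gamma}=\gamma f_h$ for $\gamma\in\Gamma$, and suppose that some coefficient of some $f_h$ is a unit. Then there are only $O(n^{d-1}p^{(d-1)n})$ finite order characters $\chi$ of $H$ such that
\[\int_H\chi(h)^{-1}f_h(x')\,dh=0\]
for some $x'\in V_n$ which supports $\chi$.
\end{thm}

\begin{proof}
We may assume that $n$ is large. By Lemma~\ref{lem:growth}(3), the image of $V_n$ in $V/T$ is covered by $O(1)$ balls $x+B(2r)$ with $x\in V_n$. We fix one of them, and consider only those $x'$ which lie in it. Note that $x+B(2r)\subseteq Y_{2r}$.

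By Theorem~\ref{thm:free} we can choose a generator $g$ of $\cO(Y_r)$ over $A_r(\Gamma_x)$, and we scale it so that $\|g\|_{Y_r}=1$. Write $f_h=\widehat f_h\cdot g$, and define
\[\cL=\sum_{h\in H/\Gamma_x}[h^{-1}]\,\widehat f_h\in A_r(H).\]

We first estimate $\cL$, writing $\|\cdot\|_t$ for the norm on $\cW_t$. Lemma~\ref{lem:norms} gives $\|\cL\|_r\le p^{dr}$. Choose $h$ such that $f_h$ has a unit coefficient, say in degree $a$. The expansion of $f_h$ about $x$ has the same reduction as $f_h$, so $f_h$ has norm at least $p^{-2ar}$ on $x+B(2r)$. As $\|g\|_{Y_{2r}}\le1$, Lemmas~\ref{lem:norms} and~\ref{lem:discs}(2) give
\[p^{-2ar}\le\|f_h\|_{Y_{2r}}\le p^{2dr}\|\widehat f_h\|_{2r}\le p^{4dr}\|\cL\|_{2r}.\]
Thus $\|\cL\|_r/\|\cL\|_{2r}\le p^{(5d+2a)r}$. By Lemma~\ref{lem:discs}(1), we can apply Lemma~\ref{lem:count} to a scalar multiple of $\cL$, with $b=O(p^{-n})$. So $\cL$ vanishes at only $O(n^{d-1}p^{(d-1)n})$ finite order characters in $\cW_{2r}(H)$.

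Now suppose that $x'\in x+B(2r)$ supports $\chi$, and consider the bounded functional
\[\ell(f)=\int_{\Gamma_x}\chi(\gamma)^{-1}(\gamma f)(x')\,d\gamma\]
on $\cO(Y_{2r})$. It is a linear combination of the evaluations at the points of the finite orbit $\Gamma_xx'$. The coefficients are non-zero, because $x'$ supports $\chi$. So $\ell$ is non-zero on polynomials, and hence on $\cO(Y_r)$.

We have $\ell(\gamma f)=\chi(\gamma)\ell(f)$ for $\gamma\in\Gamma_x$. Since the operators $D_j$ for $t=2r$ have norm at most one, it follows that $\chi\in\cW_{2r}(H)$. By continuity, $\ell(E\cdot f)=E(\chi)\ell(f)$ for all $E\in A_{2r}(\Gamma_x)$. In particular $\ell(g)\ne0$, and
\[[H:\Gamma_x]\int_H\chi(h)^{-1}f_h(x')\,dh=\sum_{h\in H/\Gamma_x}\chi(h)^{-1}\ell(f_h)=\ell(g)\cL(\chi).\]
So the integral vanishes only if $\cL(\chi)=0$.
\end{proof}

\subsection{Supported characters}

\begin{lem}\label{lem:support}
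If the constant $C_0$ in the definition of $V_n$ is large enough, then the following hold for all large $n$.
\begin{enumerate}
\item If $\p$ splits in $K$, then every character of $\Gamma$ of order $p^n$ is supported by an element of $V_n$.
\item If $\p$ does not split, and $x$ supports a character of $\Gamma$ of order $p^n$, then $x\in V_n$.
\item In either case, $\gg p^{dn}$ characters of $\Gamma$ of order at most $p^n$ are supported by some element of $V$.
\end{enumerate}
\end{lem}

\begin{proof}
Each finite order character of $\Gamma$ has the form $\chi_\beta(\exp\xi)=e(\xi\beta,1)$, where $\beta\in F_\p$ is determined modulo a fixed lattice. For large $\beta$, its order is $\asymp|\beta|$.

Let $x\in V$ have order $p^N$ modulo $T$. Its stabiliser lies between $\Gamma_N$ and $\Gamma_{N-O(1)}$, and $|x\bar x|\ll p^{2N}$. For $\gamma=\exp\xi$ we have $e(\gamma x,x)=e(\sinh(\xi)x\bar x,1)$. If $N$ is large and $\gamma$ stabilises $x$, the terms of degree at least three in $\xi$ do not contribute, and $e(\gamma x,x)=\chi_{x\bar x}(\gamma)$. So $x$ supports $\chi_{x\bar x}$.

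In the split case we can solve $x\bar x=\beta$ with $|x_w|\asymp p^{s_wn}$ for both $w$, which gives (1). In the non-split case the norms form an open subgroup of index two in $F_\p^\times$, which gives (3). For (2), the character is trivial on $\Gamma_{2N}$, so $N$ is large. It agrees on $\Gamma_N$ with $\chi_{x\bar x}$, which has order $\asymp p^{2N}$, and hence $n=2N+O(1)$.
\end{proof}

\section{Theta functions and central values}\label{sec:global}

In this section we construct the data of Subsection~\ref{subsec:setting} from the Weil representation, and prove the theorems of the introduction.

\subsection{The Weil representation of $U(1)$}
Let $U$ be the torus of norm one elements of $K/F$. We use $z\mapsto z/\bar z$ to identify characters of $\A_K^\times/\A_F^\times$ with characters of $U(\A_F)$. Let $\psi$ be the standard additive character of $F\backslash\A_F$. Fix $\delta_0\in K^\times$ of trace zero. For $\alpha\in F^\times$, put $\delta=\alpha\delta_0$ and $\langle y,y'\rangle=\Tr_{K/F}(\delta y\bar y')$.

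Let $(\rho,\mathcal S)$ be the Schr\"odinger representation attached to this symplectic form, so that
\[\rho(y)\rho(y')=\psi(\tfrac12\langle y,y'\rangle)\rho(y+y')\qquad(y,y'\in\A_K).\]
Each self-dual Hecke character $\xi$ determines a Weil representation $\omega_\xi$ of $U(\A_F)$ on $\mathcal S$, with $\omega_\xi(g)\rho(y)\omega_\xi(g)^{-1}=\rho(gy)$. We normalise these so that $\omega_{\xi\chi}=\omega_\xi\otimes\chi$. The theta functional $\theta:\mathcal S\to\C$ is invariant under $\rho(K)$ and $\omega_\xi(U(F))$. For a suitable normalisation of the inner product on $\mathcal S$, Parseval's formula gives
\begin{equation}\label{eq:parseval}
\int_{K\backslash\A_K}\theta(\rho(y)\phi)\,\overline{\theta(\rho(y)\phi')}\,dy=(\phi,\phi').
\end{equation}
We will use the following results of Rogawski, Harris--Kudla--Sweet and Yang \cite{Rog,HKS,Yan}. A convenient account is given in \cite{Bor}.

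\begin{thm}\label{thm:yang}
For each self-dual $\xi$ there are signs $\varepsilon_u(\xi_u)$, indexed by the places $u$ of $F$ and depending only on $\xi_u$, $\psi_u$ and $\delta_0$. They equal $1$ at the split places and at almost all places, their product is $\varepsilon(\xi)$, and the following hold.
\begin{enumerate}
\item If $u$ does not split in $K$, then $\omega_{\xi,u}$ has a non-zero $U(F_u)$-fixed vector if and only if $\varepsilon_u(\xi_u)=\eta_u(\alpha)$.
\item If $\int_{U(F)\backslash U(\A_F)}\theta(\omega_\xi(g)\phi)\,dg\ne0$ for some $\phi\in\mathcal S$, then $L(\frac12,\xi)\ne0$.
\end{enumerate}
\end{thm}

Let $U^\p$ be the maximal compact subgroup of $U(\A_F^{\infty,\p})$, and put
\[G=U(F)\backslash U(\A_F^\infty)/U^\p.\]
Small open subgroups of $U(F_\p)$ embed as open subgroups of this compact group. So we can write $G=\Delta\times H$, with $\Delta$ finite and $H\cong\Z_p^d$. The character group $\widehat G$ has finite index in $\Xi$. We may treat each coset separately, discarding those which contain no twist of root number $+1$. After replacing $\lambda$ by a twist, we may therefore assume that $\Xi=\widehat G$ and $\varepsilon(\lambda)=+1$.

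By class field theory we can then choose $\alpha$ with $\eta_u(\alpha)=\varepsilon_u(\lambda_u)$ for every $u$. Write $\omega=\omega_\lambda$, and choose a lattice $T\subset V=K_\p$ as in Subsection~\ref{subsec:setting}. We fix a non-zero vector
\[\phi=\phi_\infty\otimes\phi_\p\otimes\phi^\p,\]
where $\phi_\infty$ is fixed by $U(F_\infty)$, the vector $\phi_\p$ is fixed by $\rho(T)$, and $\phi^\p$ is fixed by $U^\p$. This is possible by Theorem~\ref{thm:yang}(1), since at a split place every character of the maximal compact subgroup occurs in the Weil representation. We take $\Gamma$ as in Subsection~\ref{subsec:setting}, small enough that it fixes $\phi_\p$ and embeds in $H$.

The symplectic form is positive for exactly one of the complex structures on $K\otimes\mathbb R$ given by CM types. At a real place, use this structure to write $\lambda_u(z)=(z/|z|)^{l}$. The characters of $U(F_u)$ in the Fock model are then $z\mapsto z^{(l\pm(2i+1))/2}$ for $i\ge0$, where the sign does not depend on $u$. As $l=\pm1$, the trivial character can only occur for $i=0$. So $\phi_\infty$ is the Gaussian, and the CM type in question is $\Phi$ or $\overline\Phi$. Non-ordinarity is unaffected by conjugation, so we may assume that it is $\Phi$.

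For $g\in U(\A_F^\infty)$ and $y\in V$, put
\[\Theta_g(y)=\theta(\omega(g)\rho(y)\phi)=\theta(\rho(g_\p y)\omega(g)\phi).\]
This depends only on the image of $g$ in $G$, and $\Theta_{g\gamma}(y)=\Theta_g(\gamma y)$ for $\gamma\in\Gamma$. By Theorem~\ref{thm:yang}(2), for $\chi\in\widehat G$ and $x\in V$ we have
\begin{equation}\label{eq:criterion}
\int_G\chi(g)\Theta_g(x)\,dg\ne0\quad\Longrightarrow\quad L(\tfrac12,\lambda\chi)\ne0.
\end{equation}

\subsection{Linear independence}
The next lemma plays the part of the algebraic independence result in Sinnott's method \cite{Sin}.

\begin{lem}\label{lem:independent}
The functions $\Theta_g$ with $g\in\Delta$ are linearly independent.
\end{lem}

\begin{proof}
Let $g$ represent a non-trivial element of $\Delta$. We claim that $g_\p\notin K$. Otherwise $g_\p\in U(F)$, and we may assume that $g_\p=1$. Some power of $g$ lies in $U(F)U^\p$, and has trivial component at $\p$, so it lies in $U^\p$. Since $U(\A_F^{\infty,\p})/U^\p$ is torsion-free, we get $g\in U^\p$, a contradiction.

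By the \emph{mean} of a function on $V$ we mean the limit of its averages over the lattices $p^{-a}T$. It suffices to show that the $\Theta_g$ have non-zero mean square and are pairwise orthogonal for the mean. The first assertion follows from \eqref{eq:parseval}, because $V$ equidistributes in $K\backslash\A_K$. For the second, consider
\[f(y)=\theta(\rho(u_1y)\phi_1)\,\overline{\theta(\rho(u_2y)\phi_2)},\]
where $\phi_1,\phi_2\in\mathcal S$, and $u_1,u_2\in U(F_\p)$ satisfy $u_1/u_2\notin K$. No non-trivial character of $(K\backslash\A_K)^2$ is trivial on all the points $(u_1y,u_2y)$, so these points equidistribute. The multipliers arising from the two factors of $f(y+z)$ cancel. Hence \eqref{eq:parseval} shows that $y\mapsto f(y+z)\overline{f(y)}$ has mean
\[(\rho(u_1z)\phi_1,\phi_1)\,\overline{(\rho(u_2z)\phi_2,\phi_2)}.\]
This vanishes for $z$ outside a compact subset of $V$. So $f$ has infinitely many pairwise orthogonal translates, and the average of $J$ of them has mean square $O(1/J)$. Each translate has the same average as $f$ over all large lattices. By the Cauchy--Schwarz inequality, $f$ has mean zero.
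\end{proof}

\subsection{Expansions on the formal group}\label{subsec:integrality}

\begin{prop}\label{prop:integral}
There exist a group $\cG$ as in Subsection~\ref{subsec:setting}, a theta cocycle $(c_\gamma)$, and a function $\theta_0:V\to\Qpbar^\times$ with the following properties.
\begin{enumerate}
\item $\theta_0(\gamma y)=c_\gamma(y)\theta_0(y)$ for $\gamma\in\Gamma$ and $y\in V$.
\item For each $g\in G$, the function $\Theta_g/\theta_0$ is given by a power series on $\cG$ with bounded coefficients in a finite extension of $\Q_p$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi'$ be any vector with the same components as $\phi$ at $\infty$ and $\p$, and consider the function $\Theta_{\phi'}(y)=\theta(\rho(y)\phi')$ on $\A_K$. Choose a compact open subgroup $\widehat T=\prod_uT_u$ of $\A_K^\infty$, with $T_\p=T$, such that $\rho(\widehat T)$ fixes $\phi'$. Under translation by $K$ and by $\widehat T$, the function $\Theta_{\phi'}$ is multiplied by factors which do not depend on $\phi'$. As a function of $y_\infty$, it is a fixed Gaussian times a holomorphic function. So a quotient of two such functions is a rational function on
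\[\mathcal A(\C)=K\backslash\A_K/\widehat T,\]
which is an abelian variety with complex multiplication of type $\Phi$.

We regard $\mathcal A$ as defined over a finite extension of $\Q_p$, which we enlarge as needed, and over which it has good reduction. Let $\cG$ be the $\p$-part of its $p$-divisible group. Its torsion points are $V/T$, and it is unchanged if we shrink $\widehat T$ away from $\p$. It satisfies the assumptions of Subsection~\ref{subsec:setting}, because $\Phi$ is a CM type and $\p$ is non-ordinary. In particular, all the points of $V/T$ reduce to the origin.

Call a divisor \emph{remote} if its support contains no point reducing to the origin. The pullback of a remote divisor by an isogeny is remote. The local ring $\cO_{\mathcal A,0}$ of the abelian scheme at the origin of its special fibre is regular, and hence factorial. So a rational function with remote polar divisor lies in $\cO_{\mathcal A,0}[1/p]$, and one with remote divisor is a constant multiple of a unit of $\cO_{\mathcal A,0}$.

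Define $\theta_0$ by dividing $\Theta_\phi$ by an equation, in $\cO_{\mathcal A,0}$, for the closure of its divisor. Then $\theta_0$ has remote divisor, so it is finite and non-zero on $V$. It satisfies
\begin{equation}\label{eq:quasi}
\theta_0(y+\tau)=e(\tau,y)\theta_0(y)\qquad(y\in V,\ \tau\in T).
\end{equation}
Each quotient $\Theta_{\phi'}/\theta_0$ has remote polar divisor, and so restricts to a bounded power series on $\cG$.

The group $U(F)$ is dense in $U(F_\p)$, so we may take the basis $\gamma_1,\dots,\gamma_d$ of $\Gamma$ in $U(F)$. Let $\gamma$ lie in the subgroup of $U(F)$ that these elements generate. After shrinking $\widehat T$, the quotient $\theta_0(\gamma y)/\theta_0(y)$ is a rational function with remote divisor, and it takes the value $1$ at the origin. It therefore restricts to a unit $c_\gamma$ on $\cG$. The function $\theta_0$ is locally constant on $V$, and the ring of functions on $\cG$ is the inverse limit of those on the finite flat group schemes $\cG[p^a]$. So $\gamma\mapsto c_\gamma$ extends by continuity to $\Gamma$, and (1) holds. The cocycle relation can be checked on torsion points, where it is clear, and Definition~\ref{defn:cocycle}(2) follows from \eqref{eq:quasi}.

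Finally, each element of $G$ has a representative $g=g^\p g_\p$ with $g_\p\in\Gamma$. Then $\Theta_g(y)=\Theta_{\phi'}(g_\p y)$, where $\phi'=\omega(g^\p)\phi$. So (2) follows from (1).
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Since $\Delta$ is finite, we may fix the restriction $\chi_\Delta$ of $\chi$ to $\Delta$. For $h\in H$, put
\[f_h=\theta_0^{-1}\sum_{g\in\Delta}\chi_\Delta(g)\Theta_{gh}.\]
By Proposition~\ref{prop:integral} these are bounded power series, and $f_{h\gamma}=\gamma f_h$ for $\gamma\in\Gamma$. By Lemma~\ref{lem:independent} we have $f_1\ne0$. After multiplying all of the $f_h$ by the same constant, we may assume that they lie in $R$ and that one of them has a unit coefficient. The integral in \eqref{eq:criterion} is a non-zero multiple of $\int_H\chi(h)f_h(x)\,dh$. So Theorem~\ref{thm:local}, applied to $\chi^{-1}$, gives
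\begin{equation}\label{eq:final}
\#\bigl\{\chi\in\widehat G:\text{some }x\in V_n\text{ supports }\chi^{-1},\ L(\tfrac12,\lambda\chi)=0\bigr\}\ll n^{d-1}p^{(d-1)n}.
\end{equation}

The $p$-part of the order of $\chi$ differs from the order of $\chi|_\Gamma$ by a bounded factor. It therefore remains to show that if $\varepsilon(\lambda\chi)=+1$, and $\chi|_\Gamma$ has large order $p^n$, then some $x\in V_n$ supports $\chi^{-1}$. If $\p$ splits, this is Lemma~\ref{lem:support}(1).

Suppose that $\p$ does not split. The character $\chi$ is trivial at every other non-split place, so the condition $\varepsilon(\lambda\chi)=+1$ gives $\varepsilon_\p(\lambda_\p\chi_\p)=\eta_\p(\alpha)$. By Theorem~\ref{thm:yang}(1), the character $\chi_\p^{-1}$ occurs in $\omega_\p$. The vectors $\rho(x)\phi_\p$ span this representation, so for some $x\in V$ we have
\[\int_\Gamma\chi(\gamma)\,\omega_\p(\gamma)\rho(x)\phi_\p\,d\gamma\ne0.\]
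If $\gamma x-x\in T$, then $\omega_\p(\gamma)$ multiplies $\rho(x)\phi_\p$ by $e(\gamma x,x)$. Hence $x$ supports $\chi^{-1}$, and $x\in V_n$ by Lemma~\ref{lem:support}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By hypothesis, at least one coset of $\widehat G$ in $\Xi$ survives the reduction made after Theorem~\ref{thm:yang}. In that coset, Lemma~\ref{lem:support} and \eqref{eq:final} produce $\gg p^{dn}$ characters whose order has $p$-part at most $p^n$ and whose central value is non-zero. All of these have root number $+1$, so $\bigcup_{i\le n}\Xi_i^+$ has $\asymp p^{dn}$ elements. By Theorem~\ref{thm:A}, the central value vanishes for only $O(n^dp^{(d-1)n})$ of them.
\end{proof}

\end{document}
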